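\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\para}[1]{\vspace{3mm}\noindent\textbf{#1.}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\ii}{\mathsf i}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dist}{dist}

\title[Schiffer's problem for convex obstacles]{Schiffer's problem for convex obstacles: uniqueness from a single plane wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

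\begin{document}

\begin{abstract}
We prove that a convex sound-soft obstacle with $C^{1,\alpha}$ boundary in dimension two or three is determined, among such obstacles, by the far-field pattern of one incident plane wave. The wave number and the incident direction are arbitrary, and there is no condition on the size of the obstacles or on their distance from each other. This solves Schiffer's problem in the smooth convex class. Without convexity, uniqueness is known to fail. For strictly convex obstacles, the same measurement also determines the direction and the phase of the incident wave.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns Schiffer's problem, the determination of a sound-soft obstacle from the far-field pattern of one plane wave at one wave number. We prove uniqueness for convex obstacles in the plane and in three-dimensional space. Any plane wave can be used, and the same wave distinguishes all pairs of obstacles.

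Throughout the paper $n\in\{2,3\}$, and the wave number $k>0$ is fixed. Let $D\subset\R^n$ be an obstacle and let $u^i(x)=e^{\ii kd\cdot x}$, $d\in S^{n-1}$, be the incident wave. The scattered field $v$ is the solution of
\begin{equation}\label{eq:main}
\begin{cases}
(\Delta+k^2)v=0&\text{in }\R^n\setminus\overline D,\\
v=-u^i&\text{on }\p D,\\
r^{(n-1)/2}(\p_rv-\ii kv)\to0&\text{uniformly as }r=|x|\to\infty.
\end{cases}
\end{equation}
A solution of the Helmholtz equation with this behavior at infinity is called \emph{radiating}. Its far-field pattern $v^\infty$ is defined by
\[
v(r\theta)=r^{-(n-1)/2}e^{\ii kr}\big(v^\infty(\theta)+O(r^{-1})\big),\qquad\theta\in S^{n-1}.
\]
Schiffer's problem is the question:
\begin{enumerate}[\textbf{(IP)}]
\item Does $v^\infty$, for one wave number $k$ and one direction $d$, determine $D$?
\end{enumerate}

\begin{definition}\label{def:admissible}
An \emph{admissible obstacle} is a nonempty bounded open convex set $D\subset\R^n$ whose boundary is of class $C^{1,\alpha}$ for some $0<\alpha<1$. It is \emph{strictly convex} if $\p D$ contains no line segment.
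\end{definition}

The boundary of an admissible obstacle may have flat parts, and it may or may not be real analytic.

\para{Earlier works} Schiffer proved uniqueness from infinitely many incident waves; see \cite{LP67,CK18}. His argument turns the total field $u^i+v$ into a Dirichlet eigenfunction on a region between two candidate obstacles. With a single wave, this gives a contradiction when the region is too small to have the eigenvalue $k^2$. Uniqueness was obtained in this way for obstacles that are small compared with the wavelength \cite{CS83,Gin05}, and for obstacles that are close to each other \cite{SU04}. Without a size restriction, one wave determines a polygon or a polyhedron \cite{CY03,AR05,LZ06}, a ball among balls \cite{CK19}, and an obstacle with nowhere analytic boundary \cite{HNS13}. These results use flat faces, spherical symmetry, or the absence of analyticity. They do not cover general smooth convex bodies.

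Liimatainen, Lin and Ola \cite{LLO26} studied a Schiffer-type problem for the planar Schr\"odinger equation, in which the surrounding potential is also unknown. They showed that two different obstacles can be told apart by one boundary datum, which is constructed from the pair of configurations. Our starting point was to ask when a measurement prescribed in advance is enough. We work in a known homogeneous background, as in (IP).

For general obstacles the answer to (IP) was recently shown to be negative. Wu and Yang \cite{WY26} constructed, for $n=2,3$, two obstacles with analytic boundaries and the same far-field pattern. Each consists of a strictly convex body and a common distant reflector. Yin \cite{Yin26} gave planar examples in which the common part is a finite family of disks. Diao, Liu and Tao \cite{DLT26} found nonconvex examples homeomorphic to a ball. They also showed that, for an impedance boundary condition, uniqueness fails even among smooth strictly convex obstacles. To our knowledge, the sound-soft problem for smooth convex obstacles has remained open in both dimensions.

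\para{Main result} If two convex obstacles are large, the region between them can have $k^2$ as a multiple eigenvalue, and Schiffer's argument gives no information. We use a different property of the problem: the scattered field has modulus one on both boundaries.

\begin{theorem}[Single measurement recovery of a convex obstacle]\label{thm:main}
Let $n\in\{2,3\}$, $k>0$ and $d\in S^{n-1}$. Let $D_1,D_2\subset\R^n$ be admissible obstacles, and let $v_1,v_2$ be their scattered fields for the incident wave $e^{\ii kd\cdot x}$. If
\begin{equation}\label{eq:same}
v_1^\infty=v_2^\infty\quad\text{on a nonempty open subset of }S^{n-1},
\end{equation}
then $D_1=D_2$.
\end{theorem}

Under strict convexity, the direction and the phase of the incident wave may be unknown as well.

\begin{corollary}[Simultaneous recovery]\label{cor:simultaneous}
Let $n\in\{2,3\}$ and $k>0$. Let $D_1,D_2$ be admissible obstacles, at least one of which is strictly convex. Let $v_j$ be the scattered field of $D_j$ for the incident wave $c_je^{\ii kd_j\cdot x}$, where $d_j\in S^{n-1}$, $c_j\in\C$ and $|c_j|=1$. If \eqref{eq:same} holds, then $D_1=D_2$, $d_1=d_2$ and $c_1=c_2$.
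\end{corollary}

\begin{remark}
Theorem \ref{thm:main} shows that the reflector in \cite{WY26} is indispensable: two different smooth convex bodies in free space never have the same far-field pattern for a plane wave. By \cite{DLT26}, the theorem has no analogue for general impedance conditions. We assume that both obstacles are convex. We do not treat obstacles with corners or edges, or dimensions $n\ge4$.
\end{remark}

\para{Outline of the proof} Suppose that $D_1\ne D_2$ and that \eqref{eq:same} holds. The two scattered fields then join to one radiating solution $v$ outside $\overline{D_1}\cap\overline{D_2}$. A blow-up argument shows that the obstacles overlap and that their boundaries can meet only transversally.

On each of the two regions between the obstacles, we take the harmonic function equal to zero on the inner boundary and one on the outer boundary. Their level sets define a family $C_t$, $0<t<1$, which moves from $D_1$ to $D_2$. The theorem of Gabriel and Lewis on convex rings \cite{Gab57,Lew77}, together with a comparison in wedges along $\p D_1\cap\p D_2$, shows that every $C_t$ is convex. Since $|v|^2-1$ vanishes on both boundaries, Green's formula shows that the flux of $\nabla|v|^2$ through $\p C_t$ has mean zero in $t$. An energy identity for a harmonic function between two obstacles is also used in \cite[Section 4.1]{LLO26}, there with a Neumann condition.

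On the other hand, for a radiating solution, the flux of $\nabla|v|^2$ through the boundary of a convex body is nonpositive, and it is negative for $\p D_1$. This is the contradiction. The flux inequality is a sign condition on the real part of the exterior Dirichlet-to-Neumann map, which is classical for balls \cite{Ned01,CM08}. We need it for all convex bodies and include a full proof. In the plane, the proof continues $v$ along imaginary normals, in the spirit of complex scaling up to a convex boundary \cite{SZ95}. In three dimensions, it integrates $v$ along rays, as in the Kirchhoff--Sobolev formula.

\para{Organization of the article} Section \ref{sec:prel} collects the facts about radiating solutions that we use and joins the two scattered fields. Section \ref{sec:flux} proves the flux inequality. Theorem \ref{thm:main} is proved in Section \ref{sec:obstacle}, and Corollary \ref{cor:simultaneous} in Section \ref{sec:wave}.

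\section{Preliminaries}\label{sec:prel}

A \emph{convex body} is a compact convex set with nonempty interior. The symbol $\nu$ denotes its outer unit normal, and principal curvatures are taken to be nonnegative. The dot product on $\C^n$ is bilinear, and $|a|^2=a\cdot\overline a$.

We use the following standard facts; see \cite[Chapters 2 and 3]{CK19}. Far-field patterns are real analytic. A radiating solution with zero far-field pattern vanishes near infinity (Rellich's lemma). A radiating solution on all of $\R^n$ is zero. If $\Gamma$ is the boundary of a smooth convex body and $v$ is a radiating solution on and outside $\Gamma$, then outside $\Gamma$
\begin{equation}\label{eq:green}
v(x)=\int_\Gamma\big(v(y)\,\p_{\nu(y)}\Phi(x-y)-\p_\nu v(y)\,\Phi(x-y)\big)\,dS(y).
\end{equation}
Here $\Phi(x)=\frac{\ii}4H_0^{(1)}(k|x|)$ for $n=2$ and $\Phi(x)=e^{\ii k|x|}/(4\pi|x|)$ for $n=3$. In particular, the derivatives of $v$ are again radiating. For an admissible obstacle, the solution of \eqref{eq:main} is $C^{1,\alpha}$ up to the boundary \cite[Corollary 8.36]{GT01}.

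\begin{lemma}\label{lem:rays}
Let $v$ be a radiating solution outside a compact set.
\begin{enumerate}[\rm(i)]
\item As $|x|\to\infty$, one has $\nabla|v|^2=O(|x|^{-n})$ and $\Delta|v|^2=O(|x|^{-n-1})$.
\item For every $M>0$ there is $R_0>0$ such that, for $|x|\le M$ and $e\in S^{n-1}$, the function $s\mapsto v(x+se)$ extends holomorphically from $(R_0,\infty)$ to $\{|s|>R_0,\ |\arg s|<3\pi/4\}$. The extension is smooth in $(x,e,s)$, and
\[
|v(x+se)|\le Ce^{-k\Im s}\quad\text{for }|s|>R_0,\ 0\le\arg s\le\pi/2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Use \eqref{eq:green} on a large sphere. The asymptotic expansion of $\Phi$ gives $v=|x|^{-(n-1)/2}e^{\ii k|x|}A(x)$, where $\p^\mu A=O(|x|^{-|\mu|})$ for every multi-index $\mu$. Thus $|v|^2=|x|^{1-n}|A|^2$, and (i) follows. For (ii), write
\[
|x+se-y|=s\big(1+2s^{-1}e\cdot(x-y)+s^{-2}|x-y|^2\big)^{1/2}.
\]
The right side is holomorphic for large complex $s$, where it equals $s+O(1)$. Insert it in \eqref{eq:green} and use the asymptotics of $\Phi$ and $\Phi'$.
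\end{proof}

Part (ii) applies to every derivative of $v$. By the identity theorem, the chain rule and the Helmholtz equation remain valid for the extensions.

Now let $D_1,D_2$ be admissible obstacles, and set
\[
K_j:=\overline{D_j},\qquad K_0:=K_1\cap K_2,\qquad E:=\p D_1\cap\p D_2,\qquad\Omega:=\R^n\setminus(K_1\cup K_2).
\]

\begin{lemma}\label{lem:gluing}
Let $v_j$ be the scattered field of $D_j$ for an incident wave $c_je^{\ii kd_j\cdot x}$ with $|c_j|=1$, and assume \eqref{eq:same}. Then $v_1=v_2$ on $\overline\Omega$, and $K_0$ contains more than one point.
\end{lemma}

\begin{proof}
Let $x\in\Omega$. There are unit vectors $\omega_j$ with $\omega_j\cdot(y-x)<0$ for all $y\in K_j$. Since $n\ge2$, there is a direction $e$ with $e\cdot\omega_1\ge0$ and $e\cdot\omega_2\ge0$, and the ray from $x$ in this direction stays in $\Omega$. Hence $\Omega$ is connected. Analyticity and Rellich's lemma give $v_1=v_2$ in $\Omega$, and so on $\overline\Omega$.

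The open sets $\R^n\setminus K_1$ and $\R^n\setminus K_2$ intersect in $\Omega$ and cover $\R^n\setminus K_0$. Therefore
\begin{equation}\label{eq:glued}
v:=v_j\quad\text{in }\R^n\setminus K_j,\qquad j=1,2,
\end{equation}
defines a radiating solution in $\R^n\setminus K_0$, bounded together with its gradient. If $K_0$ were empty or a single point, $v$ would extend to a radiating solution on $\R^n$, since a point is removable for bounded solutions. Then $v=0$, contrary to $|v_1|=1$ on $\p D_1$.
\end{proof}

\section{Flux inequality}\label{sec:flux}

Let $K$ be a convex body, and let $v$ be a radiating solution in $\R^n\setminus K$ such that $v$ and $\nabla v$ are bounded. For a convex body $K'\supset K$, define
\begin{equation}\label{eq:Q}
Q(K'):=\frac12\int_{\R^n\setminus K'}\Delta|v|^2\,dx=\int_{\R^n\setminus K'}\big(|\nabla v|^2-k^2|v|^2\big)\,dx.
\end{equation}
The integral converges absolutely by Lemma \ref{lem:rays}(i).

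\begin{proposition}\label{prop:flux}
Let $n\in\{2,3\}$. Then $Q(K)\ge0$. If, moreover, $v$ and $\nabla v$ extend continuously to $\p K$ and $v$ has no zero on $\p K$, then $Q(K)>0$.
\end{proposition}

In the next two subsections, $K'$ is a convex body with $C^\infty$ boundary $\Sigma$ and $K\subset\inte K'$. Lemma \ref{lem:rays}(i) and the divergence theorem give
\begin{equation}\label{eq:Qflux}
2Q(K')=-\int_\Sigma\p_\nu|v|^2\,dS.
\end{equation}
We express this flux as an integral of curvature against a nonnegative density.

\subsection{The planar identity}

Let $n=2$. Choose a smooth convex curve $\Gamma\subset\inte K'$ enclosing $K$. In \eqref{eq:green}, replace $|x-y|$ by the principal square root of $(z-y)\cdot(z-y)$. This extends $v$ to a holomorphic solution of $(\p_{z_1}^2+\p_{z_2}^2+k^2)v=0$ on the open set of $z\in\C^2$ such that $(z-y)\cdot(z-y)\notin(-\infty,0]$ for all $y\in\Gamma$.

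This set contains the points $z=x+\zeta\nu(x)$ with $x\in\Sigma$, $\Re\zeta\ge0$ and $\Im\zeta\ge0$. Indeed, $(z-y)\cdot(z-y)=(\zeta+p)^2+q^2$, where $p=\nu(x)\cdot(x-y)>0$ and $q$ is real. This number is positive if $\Im\zeta=0$, and it has positive imaginary part otherwise. For large $|\zeta|$, the extension agrees with the one in Lemma \ref{lem:rays}(ii). We write $\nabla v$ for its complex gradient.

\begin{lemma}\label{lem:2D}
Let $n=2$, and let $\kappa$ be the curvature of $\Sigma$. Then
\[
Q(K')=\int_\Sigma\kappa(x)\int_0^\infty\rho\,\big(|\nabla v|^2+k^2|v|^2\big)\big(x+\ii\rho\nu(x)\big)\,d\rho\,dS(x).
\]
\end{lemma}

\begin{proof}
Parametrize $\Sigma$ by arc length $\sigma$, with unit tangent $\tau$. Then $\nu'=\kappa\tau$ and $\tau'=-\kappa\nu$. Put $z=x(\sigma)+\ii\rho\nu(\sigma)$ and $\mu=1+\ii\rho\kappa$, so that $\p_\sigma z=\mu\tau$ and $\p_\rho z=\ii\nu$. Define
\[
w:=v(z),\qquad a:=\tau\cdot\nabla v(z),\qquad b:=\nu\cdot\nabla v(z),
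\]
and let $v_{\tau\tau}$ and $v_{\nu\nu}$ be the diagonal entries of the complex Hessian of $v$ at $z$ in the basis $\tau,\nu$. We have
\[
\p_\sigma w=\mu a,\qquad\p_\rho w=\ii b,\qquad\p_\sigma a=\mu v_{\tau\tau}-\kappa b,\qquad\p_\rho b=\ii v_{\nu\nu}.
\]
It follows that
\begin{align*}
\p_\rho\Re(\mu\overline wb)&=\rho\kappa|b|^2-\Im(\mu\overline wv_{\nu\nu})-\kappa\Im(\overline wb),\\
\p_\sigma\Im(\overline wa)&=-\rho\kappa|a|^2+\Im(\mu\overline wv_{\tau\tau})-\kappa\Im(\overline wb).
\end{align*}
Subtracting and using $v_{\tau\tau}+v_{\nu\nu}=-k^2w$, we obtain
\[
\p_\rho\Re(\mu\overline wb)-\p_\sigma\Im(\overline wa)=\rho\kappa\big(|a|^2+|b|^2+k^2|w|^2\big).
\]
Integrate over $\Sigma\times(0,\infty)$. The $\sigma$-derivative integrates to zero, and $w,a,b$ decay exponentially in $\rho$ by Lemma \ref{lem:rays}(ii). The left side therefore gives $-\int_\Sigma\Re(\overline v\,\p_\nu v)\,dS$, which is $Q(K')$ by \eqref{eq:Qflux}.
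\end{proof}

\subsection{The three-dimensional identity}

Let $n=3$. For $x\in\R^3$ and $e\in S^2$ such that the ray $\{x+se:s\ge0\}$ misses $K$, define
\begin{equation}\label{eq:FG}
F(x,e):=\int_\gamma e^{\ii ks}\nabla v(x+se)\,ds,\qquad
G(x,e):=\int_\gamma e^{\ii ks}\,\frac{v(x+se)-v(x)}s\,ds.
\end{equation}
The contour $\gamma$ runs from $0$ to a large number $R$ and then from $R$ to $R+\ii\infty$. By Lemma \ref{lem:rays}(ii), the integrands and all their derivatives decay exponentially along $\gamma$. Thus $F$ and $G$ are smooth and do not depend on $R$. We may differentiate under the integral sign and integrate by parts with no term at infinity. Write $\Delta_S$ for the Laplacian of $S^2$ in the variable $e$.

\begin{lemma}\label{lem:FG}
One has
\begin{equation}\label{eq:transport}
(e\cdot\nabla_x+\ii k)F=-\nabla v(x),\qquad\Delta_SG=v(x).
\end{equation}
The derivative of $G(x,\cdot)$ along a vector $\xi\perp e$ is $\xi\cdot F(x,e)$.
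\end{lemma}

\begin{proof}
The first identity follows by integrating $\p_s(e^{\ii ks}\nabla v(x+se))$ along $\gamma$. The last assertion follows by differentiating under the integral sign. Set $w(s):=s\,v(x+se)$. The Helmholtz equation in polar coordinates centered at $x$ reads $\Delta_S[v(x+se)]=-s(w''+k^2w)$. Hence
\[
\Delta_SG=-\int_\gamma\p_s\big(e^{\ii ks}(w'-\ii kw)\big)\,ds=w'(0)=v(x).\qedhere
\]
\end{proof}

Let $\mathcal N$ be the open set of pairs $(x,\nu)\in\R^3\times S^2$ such that $\nu\cdot(x-y)>0$ for all $y\in K$. For such a pair, $F(x,e)$ and $G(x,e)$ are defined near the closed hemisphere $\{e\cdot\nu\ge0\}$. Define the real vector
\[
Y(x,\nu):=\frac1{2\pi}\int_{\{e\in S^2:\,e\perp\nu\}}e\,|\nu\cdot F(x,e)|^2\,de,
\]
where $de$ is arc length. It is smooth on $\mathcal N$ and orthogonal to $\nu$.

Given a unit vector $\tau\perp\nu$, introduce longitude $\vartheta$ and latitude $\lambda$ by
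\[
e(\vartheta,\lambda):=\cos\lambda\,(\cos\vartheta\,\tau+\sin\vartheta\,\nu\times\tau)+\sin\lambda\,\nu.
\]
Set
\begin{equation}\label{eq:V}
V(\vartheta):=\nu\cdot F\big(x,e(\vartheta,0)\big),\qquad\mathcal E(x,\nu,\tau):=2\sum_{m\in\mathbb Z}|m|\,|a_m|^2,
\end{equation}
where $\cos\vartheta\,V(\vartheta)=\sum_ma_me^{\ii m\vartheta}$.

\begin{lemma}\label{lem:Y}
For $(x,\nu)\in\mathcal N$ and a unit vector $\tau\perp\nu$, one has
\begin{gather}
\frac1{2\pi}\int_0^{2\pi}V\,d\vartheta=-v(x),\label{eq:mean}\\
\operatorname{div}_xY(x,\nu)=\nu\cdot\nabla|v|^2(x),\label{eq:divY}\\
\tau\cdot\frac d{d\epsilon}\Big|_{\epsilon=0}Y(x,\cos\epsilon\,\nu+\sin\epsilon\,\tau)=\mathcal E(x,\nu,\tau).\label{eq:rotY}
\end{gather}
\end{lemma}

\begin{proof}
Regard $G(x,\cdot)$ as a function of $(\vartheta,\lambda)$ and put $g(\vartheta):=G(\vartheta,0)$. By Lemma \ref{lem:FG}, $V=\p_\lambda G|_{\lambda=0}$. We have
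\[
\Delta_S=\p_\lambda^2-\tan\lambda\,\p_\lambda+(\cos\lambda)^{-2}\p_\vartheta^2,\qquad\Delta_S\log(1+\sin\lambda)=-1.
\]
Thus $G+v(x)\log(1+\sin\lambda)$ is harmonic on the hemisphere $\lambda>0$ and equals $g$ on the equator. The harmonic extension of $e^{\ii m\vartheta}$ is $(\cos\lambda/(1+\sin\lambda))^{|m|}e^{\ii m\vartheta}$, whose $\lambda$-derivative on the equator is $-|m|e^{\ii m\vartheta}$. Let $\Lambda$ be the Fourier multiplier $\Lambda e^{\ii m\vartheta}=|m|e^{\ii m\vartheta}$. Then
\begin{equation}\label{eq:Vg}
V=-v(x)-\Lambda g,
\end{equation}
which gives \eqref{eq:mean}. Next, \eqref{eq:transport} and \eqref{eq:mean} yield
\[
\operatorname{div}_xY=\frac1\pi\Re\int_0^{2\pi}\overline V\,\big(-\nu\cdot\nabla v(x)-\ii kV\big)\,d\vartheta=2\Re\big(\overline{v(x)}\,\nu\cdot\nabla v(x)\big).
\]
This is \eqref{eq:divY}.

Let $R_\epsilon$ be the rotation of the plane spanned by $\nu$ and $\tau$ that sends $\nu$ to $\cos\epsilon\,\nu+\sin\epsilon\,\tau$. With $e=e(\vartheta,0)$,
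\[
Y(x,R_\epsilon\nu)=\frac1{2\pi}\int_0^{2\pi}R_\epsilon e\,\big|R_\epsilon\nu\cdot F(x,R_\epsilon e)\big|^2\,d\vartheta.
\]
At $\epsilon=0$, the derivative of $R_\epsilon e$ is $-\cos\vartheta\,\nu$, which is orthogonal to $\tau$. Therefore the left side of \eqref{eq:rotY} equals
\begin{equation}\label{eq:W}
\frac1\pi\Re\int_0^{2\pi}\cos\vartheta\,\overline V\,W\,d\vartheta,\qquad W:=\big(\tau\cdot F-\cos\vartheta\,\nu\cdot\p_\lambda F\big)\big|_{\lambda=0}.
\end{equation}
On the equator $\tau=\cos\vartheta\,e-\sin\vartheta\,\p_\vartheta e$, so $\tau\cdot F=\cos\vartheta\,e\cdot F-\sin\vartheta\,g'$. Differentiating $\p_\lambda G=\p_\lambda e\cdot F$ in $\lambda$ and using $\Delta_SG=v(x)$ gives, on the equator,
\[
\nu\cdot\p_\lambda F=\p_\lambda^2G+e\cdot F=v(x)-g''+e\cdot F.
\]
Consequently $W=(\cos\vartheta\,g')'-v(x)\cos\vartheta$. Since $m(m\pm1)\ge0$ for every integer $m$, a computation with $g=e^{\ii m\vartheta}$ shows that
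\[
(\cos\vartheta\,g')'=-\Lambda(\cos\vartheta\,\Lambda g)
\]
for all smooth $g$. Also $\Lambda\cos\vartheta=\cos\vartheta$. By \eqref{eq:Vg}, we conclude that $W=\Lambda(\cos\vartheta\,V)$. Substituting this in \eqref{eq:W} and using Parseval's identity proves \eqref{eq:rotY}.
\end{proof}

\begin{lemma}\label{lem:3D}
Let $n=3$. Let $\kappa_1,\kappa_2$ be the principal curvatures of $\Sigma$, with orthonormal principal directions $\tau_1,\tau_2$. Then
\[
2Q(K')=\int_\Sigma\sum_{j=1}^2\kappa_j\,\mathcal E(x,\nu(x),\tau_j)\,dS(x).
\]
\end{lemma}

\begin{proof}
For $x\in\Sigma$ we have $(x,\nu(x))\in\mathcal N$, and $X(x):=Y(x,\nu(x))$ is a smooth tangent vector field on $\Sigma$. For fixed $\nu$, the function $\nu\cdot Y(\cdot,\nu)$ vanishes identically, so $\operatorname{div}_xY=\sum_j\tau_j\cdot(\tau_j\cdot\nabla_x)Y$. The derivative of $\nu(x)$ along $\tau_j$ is $\kappa_j\tau_j$. The chain rule, \eqref{eq:divY} and \eqref{eq:rotY} give
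\[
\operatorname{div}_\Sigma X=\p_\nu|v|^2+\sum_{j=1}^2\kappa_j\,\mathcal E(x,\nu(x),\tau_j).
\]
Integrate over the closed surface $\Sigma$ and use \eqref{eq:Qflux}.
\end{proof}

\subsection{General convex bodies}

\begin{proof}[Proof of Proposition \ref{prop:flux}]
Choose convex bodies $K^\ell$ with $C^\infty$ boundaries $\Sigma_\ell$ such that $K\subset\inte K^\ell$ and $K^\ell\to K$ in the Hausdorff metric \cite[Section 3.4]{Sch14}. By dominated convergence, $Q(K^\ell)\to Q(K)$. Lemmas \ref{lem:2D} and \ref{lem:3D} give $Q(K^\ell)\ge0$, so $Q(K)\ge0$.

Assume now that $v$ and $\nabla v$ are continuous up to $\p K$ and that $Q(K)=0$. We show that $v$ has a zero on $\p K$.

Let $n=2$. Since $\int_{\Sigma_\ell}\kappa\,dS=2\pi$, Lemma \ref{lem:2D} gives points $x_\ell\in\Sigma_\ell$, with normals $\nu_\ell$, such that
\[
\int_0^\infty\rho\,|v(x_\ell+\ii\rho\nu_\ell)|^2\,d\rho\to0.
\]
After passing to a subsequence, $x_\ell\to x\in\p K$ and $\nu_\ell\to\nu$, where $\nu$ is the outer normal of a supporting line of $K$ at $x$. By Lemma \ref{lem:rays}(ii), the holomorphic extension of $s\mapsto v(x+s\nu)$ vanishes at $s=\ii\rho$ for all large $\rho$. It is therefore zero for all large real $s$. The ray $\{x+s\nu:s>0\}$ lies outside $K$, and $v$ is real analytic along it. Thus $v$ vanishes on the whole ray, and $v(x)=0$.

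Let $n=3$. Place the origin in $K$. Minkowski's formula $\int_{\Sigma_\ell}(\kappa_1+\kappa_2)\,x\cdot\nu\,dS=2|\Sigma_\ell|$ shows that $\int_{\Sigma_\ell}(\kappa_1+\kappa_2)\,dS$ has a positive lower bound. Lemma \ref{lem:3D} then gives points $x_\ell\in\Sigma_\ell$, with normals $\nu_\ell$ and unit tangent vectors $\tau_\ell$, such that $\mathcal E(x_\ell,\nu_\ell,\tau_\ell)\to0$. Pass to a subsequence along which these triples converge, with $x_\ell\to x\in\p K$.

The gradient of $v$ is uniformly continuous on bounded subsets of $\R^3\setminus K$. By \eqref{eq:FG} and Lemma \ref{lem:rays}(ii), the functions $V_\ell$ in \eqref{eq:V} converge uniformly to a continuous function $V$. All Fourier coefficients of $\cos\vartheta\,V$ with $m\ne0$ vanish, so this function is constant. Its value at $\vartheta=\pi/2$ is zero. Hence $V=0$, and \eqref{eq:mean} gives $v(x)=\lim v(x_\ell)=0$.
\end{proof}

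\section{Unique determination of the obstacle}\label{sec:obstacle}

We keep the notation $K_j$, $K_0$, $E$ and $\Omega$ of Section \ref{sec:prel}. Theorem \ref{thm:main} will follow from the next statement, which does not involve the incident wave. Here $\mathcal H^{n-1}$ denotes Hausdorff measure.

\begin{proposition}\label{prop:rigidity}
Let $D_1,D_2$ be admissible obstacles with $D_1\cap D_2\ne\emptyset$ and $\mathcal H^{n-1}(E)=0$. There are no radiating solutions $v_j$ in $\R^n\setminus K_j$, of class $C^1$ up to the boundary, such that
\[
|v_j|=1\ \text{ on }\p D_j\ \text{ for }j=1,2,\qquad v_1=v_2\ \text{ in }\Omega.
\]
\end{proposition}

We first check that its geometric hypotheses hold for two different obstacles with the same data. We then construct the family $C_t$ and compute the mean of $Q$ along it.

\subsection{The intersection of the boundaries}

In this subsection, the hypotheses of Theorem \ref{thm:main} are in force. Set $w_j:=\Re(u^i+v_j)$. By the boundary condition and Lemma \ref{lem:gluing},
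\begin{equation}\label{eq:nodal}
w_j=0\quad\text{on }(\p D_1\cup\p D_2)\setminus D_j.
\end{equation}
The function $w_j$ is real analytic in the connected set $\R^n\setminus K_j$. It is not identically zero, since $v_j$ tends to zero at infinity and $\Re u^i$ does not.

We use the following theorem of Kenig and Zhao \cite[Theorem 1.1]{KZ22}, which holds more generally in $C^1$-Dini domains. Suppose that a nontrivial harmonic function in a $C^{1,\alpha}$ domain vanishes continuously on a neighborhood of a boundary point $X_0$ in the boundary. Then it equals $P(X-X_0)+o(|X-X_0|^N)$ near $X_0$, where $P$ is a nonzero homogeneous harmonic polynomial of some degree $N$.

\begin{lemma}\label{lem:tangency}
Suppose that $\p D_1$ and $\p D_2$ have the same tangent hyperplane at $p\in E$. Choose Euclidean coordinates in which $p=0$ and $\p D_j$ is locally the graph $x_n=\varphi_j(x')$, with $\varphi_j(0)=0$ and $\nabla\varphi_j(0)=0$. Then every nonempty open cone $\mathcal C\subset\R^{n-1}$ with vertex $0$ contains balls, arbitrarily close to $0$, on which $\varphi_1=\varphi_2$.
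\end{lemma}

\begin{proof}
The function $e^{kt}w_j(x)$ is harmonic in $(\R^n\setminus K_j)\times\R$ and vanishes on the boundary. Apply the cited theorem at $(0,0)$. The polynomial is the limit of $r^{-N_j}e^{krt}w_j(rx)$ as $r\downarrow0$, so it does not depend on $t$. Thus
\[
w_j(x)=P_j(x)+o(|x|^{N_j}),\qquad x\in\R^n\setminus D_j,
\]
where $P_j$ is a nonzero homogeneous harmonic polynomial of degree $N_j$ on $\R^n$. The boundary condition gives $P_j(x',0)=0$. By uniqueness for the Cauchy problem, the polynomial $\p_nP_j(x',0)$ is not identically zero. Choose a closed ball $B'\subset\mathcal C$ on which neither $\p_nP_1(x',0)$ nor $\p_nP_2(x',0)$ vanishes.

Put $w_{j,r}(x):=r^{-N_j}w_j(rx)$ and $\varphi_{j,r}(x'):=r^{-1}\varphi_j(rx')$. As $r\downarrow0$, the functions $\varphi_{j,r}$ tend to zero in $C^{1,\alpha}$ on bounded sets. On bounded parts of $r^{-1}(\R^n\setminus D_j)$, the functions $w_{j,r}-P_j$ tend to zero uniformly, and they are bounded in $C^{1,\alpha}$ by the boundary Schauder estimate \cite[Corollary 8.36]{GT01}. Interpolation along vertical segments shows that $\p_n(w_{j,r}-P_j)$ also tends to zero uniformly there.

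Let $r$ be small, and suppose that $\varphi_{1,r}(x')\ne\varphi_{2,r}(x')$ for some $x'\in B'$. Let $I$ be the vertical segment joining the two graphs over $x'$. For at least one index $j$, it lies in $r^{-1}(\R^n\setminus D_j)$. Indeed, if the outer normals at $p$ agree, this holds for the obstacle with the inner graph. If they are opposite, it holds for both obstacles, which the tangent hyperplane separates. By \eqref{eq:nodal}, $w_{j,r}$ vanishes at both ends of $I$. But $\p_nw_{j,r}$ has no zero on $I$ when $r$ is small, uniformly in $x'\in B'$. This contradicts Rolle's theorem. Hence $\varphi_1=\varphi_2$ on $rB'$ for all small $r$.
\end{proof}

\begin{lemma}\label{lem:transversal}
One has $D_1\cap D_2\ne\emptyset$. If $D_1\ne D_2$, then $\mathcal H^{n-1}(E)=0$.
\end{lemma}

\begin{proof}
Suppose that $D_1\cap D_2=\emptyset$. A hyperplane $\Pi$ separates the obstacles. By Lemma \ref{lem:gluing}, $K_0$ is a nonempty compact subset of $\Pi$, and both boundaries are tangent to $\Pi$ at its points. Choose $p\in K_0$ at which a nonconstant affine function on $\Pi$ attains its maximum over $K_0$. Then an open half-space of $\Pi$ with $p$ on its boundary misses $K_0$. Over this half-space $\varphi_1\ne\varphi_2$, since a common point of the graphs belongs to $K_0$. This contradicts Lemma \ref{lem:tangency}.

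Place the origin in $D_1\cap D_2$ and write $\p D_j=\{\rho_j(\theta)\theta:\theta\in S^{n-1}\}$, with $\rho_j\in C^1(S^{n-1})$. Consider the closed set
\[
T:=\{\theta\in S^{n-1}:\rho_1(\theta)=\rho_2(\theta),\ \nabla\rho_1(\theta)=\nabla\rho_2(\theta)\}.
\]
If $D_1\ne D_2$, then $T\ne S^{n-1}$. Suppose that $T\ne\emptyset$. There is a small open geodesic ball $B\subset S^{n-1}\setminus T$ with a point $\theta_0\in T$ on its boundary. The boundaries of the obstacles are tangent at $p=\rho_1(\theta_0)\theta_0$.

In the coordinates of Lemma \ref{lem:tangency}, the map that sends $\theta$ to the $x'$-coordinate of $\rho_1(\theta)\theta$ is a $C^1$ diffeomorphism near $\theta_0$. The image of $B$ therefore contains $\{x'\in\mathcal C:|x'|<\epsilon\}$ for some open cone $\mathcal C$ and some $\epsilon>0$. By that lemma, $\rho_1=\rho_2$ on a nonempty open subset of $B$. This subset lies in $T$, which is impossible.

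Hence $T=\emptyset$, so zero is a regular value of $\rho_1-\rho_2$. The set $E$ is then empty or a compact $C^1$ submanifold of dimension $n-2$.
\end{proof}

\subsection{Harmonic interpolation between convex obstacles}

In this subsection, $D_1$ and $D_2$ are any admissible obstacles with $0\in D_1\cap D_2$. For $\{i,j\}=\{1,2\}$, set
\[
U_j:=D_j\setminus K_i.
\]
This open set may be empty. Its boundary is contained in the union of the inner part $\p D_i\cap D_j$, the outer part $\p D_j\setminus K_i$, and $E$.

For $1/2<\lambda<1$, let $h_j^\lambda\in C(\R^n)$ be equal to $0$ on $\lambda K_0$, equal to $1$ outside $D_j$, and harmonic in $D_j\setminus\lambda K_0$. The theorem of Gabriel and Lewis \cite{Gab57,Lew77} states that, for such a capacitary potential between two strictly nested convex bodies, the sets $\{h_j^\lambda<t\}$, $0<t<1$, are convex. By the maximum principle, $h_j^\lambda$ decreases as $\lambda\uparrow1$. Define
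\[
h_j:=\lim_{\lambda\uparrow1}h_j^\lambda.
\]
Then $h_j$ is harmonic in $U_j$, equals $0$ in $D_1\cap D_2$, and equals $1$ outside $D_j$. Each set $\{h_j<t\}$ is an increasing union of open convex sets, so it is open and convex.

The boundaries of $\lambda K_0$ and $D_j$ are uniformly Lipschitz. The local boundary H\"older estimate \cite[Theorem 8.27]{GT01} thus holds uniformly in $\lambda$. It shows that $h_j$ is continuous, with value $0$, at the points of $\p D_i\cap D_j$, and continuous, with value $1$, at the points of $\p D_j\setminus K_i$. By boundary regularity, $h_j$ is $C^1$ on $\overline{U_j}\setminus E$. The radial segment through a point of $U_j$ joins the inner part of the boundary to the outer part inside $U_j$. The strong maximum principle and the interior gradient estimate give
\begin{equation}\label{eq:hj}
0<h_j<1,\qquad|\nabla h_j(x)|\le\frac C{\dist(x,\p U_j)}\qquad\text{in }U_j.
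\end{equation}

For $0<t<1$, define
\[
A_t:=\{h_2<t\},\qquad B_t:=\{h_1<1-t\},\qquad C_t:=A_t\cup B_t.
\]
Thus
\begin{equation}\label{eq:AB}
K_1\cap D_2\subset A_t\subset D_2,\qquad K_2\cap D_1\subset B_t\subset D_1.
\end{equation}
The parameters $t$ and $1-t$ are chosen so that the two sets fit together along $E$.

\begin{lemma}\label{lem:wedge}
For every $p\in E$ and $0<t<1$, there is a unit vector $\omega$ such that $(x-p)\cdot\omega<0$ for all $x\in C_t$.
\end{lemma}

\begin{proof}
Let $\nu_j$ be the outer normal of $D_j$ at $p$. If $\nu_1=\nu_2$, take $\omega=\nu_1$. Otherwise, the angle $\beta$ between the normals lies in $(0,\pi)$, since the obstacles overlap. Let $\omega$ be obtained by rotating $\nu_1$ toward $\nu_2$ through the angle $t\beta$. Choose polar coordinates $(r,\vartheta)$ for the projection of $x-p$ onto the plane of the normals, in such a way that
\[
(x-p)\cdot\nu_1=r\sin\vartheta,\quad(x-p)\cdot\nu_2=r\sin(\vartheta-\beta),\quad(x-p)\cdot\omega=r\sin(\vartheta-t\beta).
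\]
In $D_2$ we have $r>0$, and we may take $\beta-\pi<\vartheta<\beta$.

The open set $O:=D_2\cap\{\vartheta>0\}$ misses $K_1$. Both $h_2^\lambda$ and $\vartheta/\beta$ are harmonic in $O$, and $0<\vartheta/\beta<1$ there. A point of $\p O$ either lies on $\p D_2$, where $h_2^\lambda=1$, or lies in $D_2$ and has $\vartheta=0$. Hence $\liminf(h_2^\lambda-\vartheta/\beta)\ge0$ at every point of $\p O$. Applying the maximum principle and letting $\lambda\uparrow1$, we obtain
\[
h_2\ge\vartheta/\beta\quad\text{in }O.
\]
Every point of $A_t$ therefore satisfies $\beta-\pi<\vartheta<t\beta$, and so $(x-p)\cdot\omega<0$ on $A_t$.

The same vector $\omega$ is obtained by rotating $\nu_2$ toward $\nu_1$ through the angle $(1-t)\beta$. Interchanging the obstacles and replacing $t$ by $1-t$ gives the inequality on $B_t$.
\end{proof}

\begin{lemma}\label{lem:convex}
For every $0<t<1$, the set $C_t$ is convex, and $K_0\subset\overline{C_t}$.
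\end{lemma}

\begin{proof}
By \eqref{eq:AB}, $A_t\cap B_t=D_1\cap D_2=\inte K_0$, which gives the inclusion. Let $g_A$ and $g_B$ be the Minkowski functionals of $A_t$ and $B_t$, and put $g:=\min(g_A,g_B)$. Then $C_t=\{g<1\}$. We claim that every $x\in\R^n$ admits an affine function $L$ with $L(x)=g(x)$ and $L\le g$ near $x$.

For $x=0$, take $L=0$. If $g_A(x)\ne g_B(x)$, then $g$ agrees near $x$ with a convex function, and the claim is clear. In the remaining case we may assume, by homogeneity, that $g_A(x)=g_B(x)=1$. Then $x\in\p K_0$ and $x\notin A_t\cup B_t$. By \eqref{eq:AB}, $x\in E$. Let $\omega$ be given by Lemma \ref{lem:wedge} with $p=x$. Since $0\in C_t$, we have $x\cdot\omega>0$. The function $L(y):=(y\cdot\omega)/(x\cdot\omega)$ is less than $1$ on $C_t$, so $L\le g$ everywhere. This proves the claim.

A continuous function with this property is convex. To see this, restrict it to a segment and subtract the affine function with the same values at the ends. If the difference had a positive maximum, consider the first point where it is attained. An affine minorant touching at this point must be constant, so the difference is constant nearby, a contradiction. Hence $g$ is convex, and so is $C_t$.
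\end{proof}

\subsection{The mean flux and the contradiction}

Suppose now that $D_j$ and $v_j$ have all the properties listed in Proposition \ref{prop:rigidity}. Translate so that $0\in D_1\cap D_2$. Define $v$ in $\R^n\setminus K_0$ by \eqref{eq:glued}. It is a radiating solution, and $v$ and $\nabla v$ are bounded. Let $Q$ be given by \eqref{eq:Q} for this solution.

\begin{lemma}\label{lem:meanflux}
One has $\displaystyle\int_0^1Q(\overline{C_t})\,dt=0$.
\end{lemma}

\begin{proof}
Set $f:=|v|^2-1$ and $\chi:=\min(h_1,h_2)$. The function $\chi$ equals $0$ on $K_0\setminus E$, equals $h_j$ in $U_j$, and equals $1$ outside $D_1\cup D_2$. It is locally Lipschitz in $\R^n\setminus E$. For every $x$, the set of $t\in(0,1)$ with $x\notin C_t$ has length $\chi(x)$. Since $\Delta f$ is integrable on $\R^n\setminus K_0$, Fubini's theorem gives
\begin{equation}\label{eq:fubini}
2\int_0^1Q(\overline{C_t})\,dt=\int_{\R^n\setminus K_0}\chi\,\Delta f\,dx.
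\end{equation}

Let $\{i,j\}=\{1,2\}$. In $U_j$ we have $f=|v_i|^2-1$, which is $C^1$ on $\overline{U_j}$. It vanishes on $\p D_i$. It also vanishes on $\p D_j\setminus K_i$, because $v_i=v_j$ there by continuity from $\Omega$. Thus $f=0$ on $\p U_j$, and $|f(x)|\le C\dist(x,\p U_j)$ in $U_j$. Together with \eqref{eq:hj}, this gives
\begin{equation}\label{eq:fh}
|f|\,|\nabla h_j|\le C\quad\text{in }U_j.
\end{equation}

Let $E_\delta$ be the $\delta$-neighborhood of $E$. Since $E$ is a compact subset of the $C^1$ hypersurface $\p D_1$ and has measure zero in it,
\begin{equation}\label{eq:Edelta}
|E_\delta|\le C\delta\,\mathcal H^{n-1}(\p D_1\cap E_{2\delta})=o(\delta).
\end{equation}
Choose Lipschitz functions $0\le\eta_\delta\le1$ with $\eta_\delta=0$ in $E_\delta$, $\eta_\delta=1$ outside $E_{2\delta}$, and $|\nabla\eta_\delta|\le\delta^{-1}$. If $E$ is empty, take $\eta_\delta=1$. The function $\chi\eta_\delta$ is Lipschitz, vanishes on $K_0$, and equals one near infinity. Integrating by parts and using $\nabla f=O(|x|^{-n})$, we obtain
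\[
\int_{\R^n\setminus K_0}\chi\eta_\delta\,\Delta f\,dx=-\int_{\R^n\setminus K_0}\chi\,\nabla\eta_\delta\cdot\nabla f\,dx-\sum_{j=1}^2\int_{U_j}\eta_\delta\nabla h_j\cdot\nabla f\,dx.
\]
The function $\eta_\delta f$ is Lipschitz on $\overline{U_j}$ and vanishes on $\p U_j$ and near $E$. Since $h_j$ is harmonic in $U_j$ and its gradient is bounded away from $E$, we have $\int_{U_j}\nabla h_j\cdot\nabla(\eta_\delta f)\,dx=0$. Therefore
\[
\int_{\R^n\setminus K_0}\chi\eta_\delta\,\Delta f\,dx=-\int_{\R^n\setminus K_0}\chi\,\nabla\eta_\delta\cdot\nabla f\,dx+\sum_{j=1}^2\int_{U_j}f\,\nabla h_j\cdot\nabla\eta_\delta\,dx.
\]
By \eqref{eq:fh} and the boundedness of $\nabla f$, the right side is at most $C\delta^{-1}|E_{2\delta}|$ in absolute value. This tends to zero by \eqref{eq:Edelta}. The left side tends to the integral in \eqref{eq:fubini}, which is therefore zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigidity}]
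Suppose that $v_1$ and $v_2$ exist. By Lemma \ref{lem:convex}, each $\overline{C_t}$ is a convex body containing $K_0$. Proposition \ref{prop:flux} gives $Q(\overline{C_t})\ge0$ for all $0<t<1$.

By \eqref{eq:hj}, each point of $U_1$ belongs to $C_t$ for all small $t$, and each point of $U_2$ lies outside $C_t$ for all small $t$. Hence the characteristic function of $C_t$ tends to that of $D_1$ almost everywhere as $t\downarrow0$. Dominated convergence gives $Q(\overline{C_t})\to Q(K_1)$. Outside $K_1$ we have $v=v_1$, which is $C^1$ up to the boundary and has modulus one there. By the second part of Proposition \ref{prop:flux}, $Q(K_1)>0$. It follows that $\int_0^1Q(\overline{C_t})\,dt>0$, contrary to Lemma \ref{lem:meanflux}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $D_1\ne D_2$. Lemma \ref{lem:transversal} gives $D_1\cap D_2\ne\emptyset$ and $\mathcal H^{n-1}(E)=0$. The scattered fields agree in $\Omega$ by Lemma \ref{lem:gluing}, and $|v_j|=|u^i|=1$ on $\p D_j$. This contradicts Proposition \ref{prop:rigidity}.
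\end{proof}

\section{Unique determination of the incident wave}\label{sec:wave}

\begin{proof}[Proof of Corollary \ref{cor:simultaneous}]
If $(c_1,d_1)=(c_2,d_2)$, divide the fields by $c_1$ and apply Theorem \ref{thm:main}. We show that $(c_1,d_1)\ne(c_2,d_2)$ is impossible.

If the obstacles were disjoint, the convex set $K_0$ would lie in the boundary of each of them. By strict convexity it would contain at most one point, contrary to Lemma \ref{lem:gluing}. Thus we may assume that $0\in D_1\cap D_2$.

For $x\in E$ and $s>1$, the point $sx$ lies in $\Omega$. Hence $E\subset\overline\Omega$, and Lemma \ref{lem:gluing} and the boundary conditions give
\[
c_1e^{\ii kd_1\cdot x}=c_2e^{\ii kd_2\cdot x},\qquad x\in E.
\]
If $d_1=d_2$, then $c_1\ne c_2$ and $E$ is empty. If $d_1\ne d_2$, then $E$ is contained in finitely many hyperplanes orthogonal to $d_1-d_2$. The boundary of a strictly convex obstacle meets each hyperplane in a set of zero $\mathcal H^{n-1}$ measure. In both cases $\mathcal H^{n-1}(E)=0$. Since $|v_j|=1$ on $\p D_j$ and $v_1=v_2$ in $\Omega$, this contradicts Proposition \ref{prop:rigidity}.
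\end{proof}

\end{document}
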